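\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Per}{\mathcal{P}}
\DeclareMathOperator{\rk}{rk}

\title[Spheres whose energy functional is almost perfect]{On metrics on spheres\\ whose energy functional is almost perfect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the energy functional on the free loop space of a Riemannian sphere of dimension at least three is perfect modulo $2$ if and only if the metric is Zoll, and that otherwise its failure to be perfect is unbounded. We deduce that a Morse--Bott metric whose prime closed geodesics have bounded length is Zoll, and that every metric of nonconstant curvature has infinitely many prime closed geodesics up to isometry.
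\end{abstract}
\maketitle

\section{Introduction}

A Riemannian metric is called \emph{Zoll} if all of its geodesics are closed and have the same least period. Ziller showed that the energy functional on the free loop space of a compact symmetric space is perfect modulo $2$ \cite{Zi77}, and on spheres this property is shared by all Zoll metrics (cf.\ \cite{GH}). For general metrics even the existence of infinitely many closed geodesics is a recent result. It was obtained for spheres by OpenAI \cite{OAI}, for the simply connected compact rank one symmetric spaces by Chen, Deng and Zhang \cite{CDZ}, and for finite fundamental group in \cite{Wa,CDZ2}. These theorems do not tell a Zoll metric from any other. The geodesics they provide could all have the same length, or all be images of one geodesic under isometries. On the other hand, Cristofaro-Gardiner and Mazzucchelli proved that a Reeb flow on a closed $3$-manifold is Zoll once its closed orbits have the same least period, and they asked whether this persists in higher dimensions \cite{CGM}.

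Let $M=S^n$, $n\geq 3$, carry a smooth Riemannian metric. Let $\Lambda$ be its free loop space and $\Lambda^a$ the set of loops of energy less than $a^2$. We call $a>0$ \emph{regular} if it is not the length of a closed geodesic, prime or iterated. For regular $a$ we set
\[
W(a)=\dim\ker\big(H_*(\Lambda^a,M;\F)\to H_*(\Lambda,M;\F)\big),
\]
where $M$ stands for the constant loops. This is the number of finite bars in the barcode of the energy that contain the level $a$. The energy is \emph{perfect} if $W$ vanishes identically. Our main result is the following alternative.

\begin{thmA}
For a Riemannian metric on $S^n$, $n\geq3$, exactly one of the following holds.
\begin{enumerate}
\item The metric is Zoll and $W\equiv 0$.
\item The function $W$ is unbounded. More precisely, for every $C$ there is a nonempty open interval $I$ such that $W(a)>C$ for all regular $a\in\bigcup_{k\geq0}2^kI$.
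\end{enumerate}
\end{thmA}

Earlier variational characterizations of Zoll metrics assume that certain min-max values coincide \cite{MS,GGM}. Here such a coincidence is derived from a bound on $W$, and nothing is assumed about the set of closed geodesics.

To state the consequences for closed geodesics, let $\gamma$ be a prime closed geodesic of length $\ell$. Adapting a term from \cite{CMY}, we call $q\ell$ a \emph{virtual period} if $q=1$, or if a primitive $q$-th root of unity is an eigenvalue of the linearized Poincar\'e map of $\gamma$. Let $\Per\subset(0,\infty)$ be the set of all virtual periods. Each number occurs in $\Per$ once, however many geodesics give rise to it.

\begin{thmB}
If a Riemannian metric on $S^n$, $n\geq3$, is not Zoll, then $\sum_{p\in\Per}1/p=\infty$.
\end{thmB}

We call two closed geodesics \emph{congruent} if an isometry maps the image of one onto that of the other.

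\begin{corC}
Let $g$ be a Riemannian metric on $S^n$, $n\geq3$.
\begin{enumerate}
\item If the energy is a Morse--Bott function and $g$ is not Zoll, then the reciprocals of the distinct lengths of prime closed geodesics have infinite sum. In particular, these lengths are unbounded.
\item If $g$ does not have constant curvature, then there are infinitely many congruence classes of prime closed geodesics, and the sum of the reciprocal lengths over these classes is infinite.
\end{enumerate}
\end{corC}

Part (2) strengthens the theorem of \cite{OAI} and fails for the round metric. For homogeneous spaces the problem of finding non-congruent closed geodesics was studied in \cite{Zi76}. Part (1) answers the question of \cite{CGM} for Morse--Bott metrics on spheres. We do not settle that question for all metrics. By Theorem B, a counterexample on a sphere would need roots of unity of infinitely many different orders among the eigenvalues of its Poincar\'e maps.

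Section \ref{sec:pre} collects the background, and Theorem A is proved in Section \ref{sec:proof}. The proof builds on an idea from \cite{OAI}. There one counts the classes in the reversal-equivariant cohomology of $\Lambda^a$ that do not extend to $\Lambda$, and uses an evaluation class to show that this count does not drop when $a$ is doubled. Smith inequalities had been applied to barcodes in a similar spirit in \cite{Sh,CGG}. In \cite{OAI,CDZ} the count is bounded by means of index estimates for finitely many geodesics. We make two additions. First, we truncate the Borel construction, so that the count is controlled by $W$ for every metric. Second, we exhibit another monotone quantity, which records the Jordan type of multiplication by the characteristic class of the reversal. Together they force the top class of the projectivized tangent bundle to be nonzero near a single critical level. Theorem B and Corollary C follow in Section \ref{sec:periods} from a version of the Gromoll--Meyer iteration argument for critical sets that need not be manifolds.

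\section{Preliminaries}\label{sec:pre}

Throughout, $M=S^n$ with $n\geq3$, and (co)homology has coefficients in $\F$.

\subsection{The loop space and its symmetries}\label{sub:loop}
Let $\Lambda$ be the Hilbert manifold of $H^1$-maps $\mathbb{R}/\Z\to M$, with energy $\int_0^1|\dot\gamma|^2dt$. The energy satisfies the Palais--Smale condition, and its negative gradient flow is $\mathrm{O}(2)$-equivariant; see \cite{Hi}. We use the commuting involutions
\[
(r\gamma)(t)=\gamma(-t),\qquad(\tau\gamma)(t)=\gamma(t+\tfrac12),
\]
and the groups $R=\langle r\rangle$ and $K=\langle r,\tau\rangle$. For regular $a$ the set $\Lambda^a$ is $K$-homotopy equivalent, relative to $M$, to a compact manifold with boundary consisting of broken geodesics. The regular values form an open set, which is dense by Sard's theorem. If $b$ is regular, then so is $b/2$. Traversing loops twice identifies $\Lambda^{b/2}$ with the fixed point set of $\tau$ in $\Lambda^b$, and this identification is $R$-equivariant.

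We write $H^*(BK)=\F[u,w]$, where $u$ and $w$ are the characters with $u(\tau)=w(r)=1$ and $u(r)=w(\tau)=0$. Restriction to $R$ sets $u=0$. Since the evaluation $\gamma\mapsto\gamma(0)$ is $R$-invariant, the generator of $H^n(M)$ pulls back to a class $e\in H^n_R(\Lambda)$ with $e^2=0$. Let $R$ act on the unit tangent bundle $SM$ by $v\mapsto-v$. The Stiefel--Whitney classes of $M$ are trivial, so
\[
\mathcal S:=H_R^*(SM)=H^*(PTM)=\F[w,e]/(w^n,e^2).
\]

\subsection{Zoll metrics}\label{sub:zoll}
If all geodesics of a metric on $S^n$ are closed, then the metric is Zoll. This is due to Radeschi and Wilking for $n\geq4$ \cite{RW} and to Dittmer for $n=3$ \cite{Di}.

The energy of a Zoll metric is a Morse--Bott function. Its nonconstant critical manifolds are the sets $C_j\cong SM$ of $j$-fold iterates, $j\geq1$. As all normal Jacobi fields are periodic, $C_j$ has index $ji+(j-1)(n-1)$, where $i$ is the index of $C_1$ (cf.\ \cite{Be,GH}). Thus $i$ is the lowest degree in which $H_*(\Lambda,M)$ is nonzero, and the round metric shows $i=n-1$. Hence $C_j$ has index
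\[
i_j=(2j-1)(n-1).
\]
In particular, the Betti numbers of $(\Lambda,M)$ are bounded. Moreover, all Zoll metrics have the same Morse--Bott series. For the round metric this series equals the Poincar\'e series of $(\Lambda,M)$ \cite{Zi77}. Therefore $W\equiv0$ for every Zoll metric.

\subsection{Resonance and filling}
We use the following two estimates. The first is the resonance theorem of Hingston and Rademacher \cite[Thm.~1.1]{HR}. The second is the uniform filling theorem \cite[Thm.~6.1]{OAI}. Both are also proved in \cite{CDZ}.

\begin{thm}\label{thm:input}
For every Riemannian metric on $S^n$, $n\geq3$, there are constants $\alpha,C_0,D>0$ such that for all $a>0$ and all $j$ the following hold.
\begin{enumerate}
\item The map $H_j(\Lambda^a,M)\to H_j(\Lambda,M)$ is surjective if $j\leq\alpha a-C_0$ and zero if $j\geq\alpha a+C_0$.
\item Its kernel maps to zero in $H_j(\Lambda^{a+D},M)$.
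\end{enumerate}
\end{thm}

\section{Proof of the main result}\label{sec:proof}

\subsection{The truncated Borel construction}
Fix $N=8(n-1)$. On any auxiliary sphere $S^m$ we let $r$ act antipodally and $\tau$ trivially. Set
\[
B_a=H_R^*\big((\Lambda^a,M)\times S^N\big),\qquad A_a=H_K^*\big((\Lambda^a,M)\times S^N\big),
\]
and let $B$ and $A$ be the corresponding groups for $(\Lambda,M)$. Let $V_a$ be the image of $B\to B_a$. For regular $a$ the space $B_a$ is finite-dimensional, and we put
\[
T(a)=\dim B_a-\dim V_a .
\]
Up to isomorphism, $V_a$ and $B_a$ are constant along intervals of regular values.

\begin{lem}\label{lem:trunc}
There is a constant $C_1$ with the following properties.
\begin{enumerate}
\item The map $B^j\to B_a^j$ is injective if $j\leq\alpha a-C_1$ and zero if $j\geq\alpha a+C_1$.
\item We have $T(a)\leq C_1(1+W(a))$ for all regular $a$.
\end{enumerate}
\end{lem}
\begin{proof}
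We apply Theorem \ref{thm:input}. In degrees $q\geq\alpha a+C_0$ the maps $H_q(\Lambda^a,M)\to H_q(\Lambda^{a+D},M)$ vanish. In degrees $q\leq\alpha a-C_0$ the boundary map identifies $H_q(\Lambda,\Lambda^a)$ with the kernel of $H_{q-1}(\Lambda^a,M)\to H_{q-1}(\Lambda,M)$, and likewise at $a+D$. So in these degrees the maps $H_q(\Lambda,\Lambda^a)\to H_q(\Lambda,\Lambda^{a+D})$ vanish.

For an $R$-pair $(X,X')$ the cells of $\mathbb{RP}^N$ give a natural spectral sequence converging to $H_R^*((X,X')\times S^N)$. Its terms are $E_1^{p,q}\cong H^q(X,X')$ for $0\leq p\leq N$, and zero otherwise. A composition of $N+1$ maps, each zero on $E_1$ in total degree $j$, is therefore zero in degree $j$. Put $D'=(N+1)D$ and let $C_1$ be large. For $j\geq\alpha a+C_1$ it follows that $B^j_{a+D'}\to B^j_a$ is zero. For $0\leq j\leq\alpha a-C_1$ it follows that
\[
H_R^j\big((\Lambda,\Lambda^a)\times S^N\big)\to H_R^j\big((\Lambda,\Lambda^{a-D'})\times S^N\big)
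\]
is zero, so that the left hand side maps to zero in $B^j$. This proves (1).

The cokernel of $B^j\to B_a^j$ embeds in $H_R^{j+1}((\Lambda,\Lambda^a)\times S^N)$. By the spectral sequence, the degrees $j\leq\alpha a-C_0-1$ thus contribute at most $(N+1)W(a)$ to $T(a)$. The other degrees contribute at most
\[
(N+1)\sum_{q>\alpha a-C_0-1-N}\dim H_q(\Lambda^a,M).
\]
By Theorem \ref{thm:input} (1), this sum exceeds $W(a)$ by at most a bounded number of Betti numbers of $(\Lambda,M)$. Now (2) follows.
\end{proof}

\subsection{The cohomology of the whole loop space}
Let $b\in(0,\infty]$, where $b=\infty$ refers to $\Lambda$. Restriction to the fixed point set of $\tau$ defines an $\F[u,w]$-linear map
\[
\rho_b:A_b\to B_{b/2}[u].
\]
We say that a class in $B$ \emph{lifts} if it lies in the image of $A\to B$. The next statement is a truncated form of the splitting into odd and even classes in \cite{OAI,CDZ}.

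\begin{prp}\label{prp:global}
The group $B$ is a free $\mathcal S$-module on classes $x_j,x_j'$, $j\geq1$, of degrees $i_j$ and $i_j+N$. Write
\[
B=O\oplus eO\oplus E,
\]
where $O$ is the $\F[w]$-span of the generators with odd $j$, and $E$ is the $\mathcal S$-span of those with even $j$. Then every class in $E$ lifts, and every class in $O$ has a lift in $\ker\rho_\infty$.
\end{prp}
\begin{proof}
The statement does not involve the metric, so we work with the round one. Let $X_j$ be a sublevel set just above $C_j$, and let $X_0\simeq M$ be a low sublevel set. Let $G$ be $R$ or $K$. By Morse--Bott theory $H_G^*(X_j,X_{j-1})$ is the free $H_G^*(C_j)$-module on a Thom class of degree $i_j$. Since $i_{j+1}-i_j=2(n-1)\geq4$, we obtain
\begin{equation}\label{eq:conn}
H_G^q(\Lambda,X_{j-1})=0\ \text{ for }q<i_j,\qquad H_G^{i_j}(\Lambda,X_{j-1})\cong\F ,
\end{equation}
and the generator restricts to the Thom class. We denote it by $x_j$ for $G=R$ and by $\tilde x_j$ for $G=K$, so that $\tilde x_j$ restricts to $x_j$. We proceed in four steps.

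\medskip\noindent a) The classes $w$ and $e$ are defined on $\Lambda$ and generate $H_R^*(C_j)=\mathcal S$. Hence the sequences
\[
0\to H_R^*(\Lambda,X_j)\to H_R^*(\Lambda,X_{j-1})\to H_R^*(X_j,X_{j-1})\to0
\]
are exact. As $i_j+n<i_{j+1}$, we get $w^nx_j=0$ from \eqref{eq:conn}. So $H_R^*(\Lambda,M)$ is the free $\mathcal S$-module on the $x_j$.

For $q\leq n+1$ the group $H_K^{i_j+q}(\Lambda,X_j)$ is zero or spanned by $\tilde x_{j+1}$, so it injects into $H_R^*(\Lambda,X_j)$. Together with the exact sequence this gives:
\begin{itemize}
\item[$(*)$] A class in $H_K^{i_j+q}(\Lambda,X_{j-1})$ with $q\leq n+1$ vanishes if its restrictions to $(X_j,X_{j-1})$ and to the group $R$ both vanish.
\end{itemize}

\medskip\noindent b) Let $j$ be odd. Then $C_j$ is the space of orthonormal pairs in $\mathbb{R}^{n+1}$, and $K$ changes the signs of the two vectors by the characters $u$ and $u+w$. The quotient is the manifold of pairs of orthogonal lines. Its cohomology $H_K^*(C_j)$ is generated by $u$ and $w$, and $u^{n+1}=(u+w)^{n+1}=0$ holds in it. By $(*)$ we have
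\[
u^{n+1}\tilde x_j=(u+w)^{n+1}\tilde x_j=0,\quad\text{and hence}\quad w^{2n+1}\tilde x_j=0 .
\]

\medskip\noindent c) Let $j$ be even. Then $\tau$ acts trivially on $C_j$ and $H_K^*(C_j)=\mathcal S[u]$. By $(*)$ we have $w^n\tilde x_j=0$. Consider $e$ times the Thom class in $H_K^*(X_j,X_{j-1})$. Its coboundary in $H_K^{i_j+n+1}(\Lambda,X_j)$ becomes zero on restriction to $R$, and so it is zero by a). The class therefore extends to some $\tilde y_j\in H_K^{i_j+n}(\Lambda,X_{j-1})$, which restricts to $ex_j$ by \eqref{eq:conn}.

The class $w^n\tilde y_j$ comes from $H_K^{i_{j+1}+2}(\Lambda,X_j)$. This group injects into $H_K^*(X_{j+1},X_j)$ by \eqref{eq:conn}, so by b) it is contained in $\F[u,w]\tilde x_{j+1}$. We conclude that $w^{3n+1}\tilde y_j=0$.

\medskip\noindent d) From now on we regard all these classes as classes on $(\Lambda,M)$. Let $\pi$ denote the projection that forgets the sphere factor, and let $\pi_!$ be integration over that factor. By the Gysin sequence, the kernel of $\pi_!$ on $H_G^*((\Lambda,M)\times S^m)$ is the image of $\pi^*$, and its image is the kernel of $w^{m+1}$. The sphere $S^{3n}\subset S^N$ is the zero set of $N-3n$ coordinate functions. The Gysin map $\iota_!$ of this inclusion thus satisfies
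\[
\iota_!\pi^*=w^{N-3n}\pi^*,\qquad\pi_!\iota_!=\pi_! .
\]
All these maps are natural and linear over $H_G^*(\Lambda)$. Given $y\in H_G^*(\Lambda,M)$ with $w^{3n+1}y=0$, choose a class $\xi$ on $(\Lambda,M)\times S^{3n}$ with $\pi_!\xi=y$ and put $y'=\iota_!\xi$.

Note that $N-3n\geq n$ and that $w^n$ annihilates $H_R^*(\Lambda,M)$. So for $G=R$ the class $y'$ is always defined and does not depend on $\xi$. The map $y\mapsto y'$ is then an $\F[w,e]$-linear splitting of the Gysin sequence
\[
0\to H_R^*(\Lambda,M)\to B\to H_R^{*-N}(\Lambda,M)\to0 .
\]
This proves the first claim, where we write $x_j$ for $\pi^*x_j$. By b) and c) the construction also applies to all $\tilde x_j$ and $\tilde y_j$. Hence $x_j$ and $x_j'$ lift for all $j$, and $ex_j$ and $ex_j'$ lift for even $j$.

Finally, let $j$ be odd. As $\tilde x_j$ is $u$-torsion, its restriction to the fixed point set of $\tau$ is zero in $H_R^*(\Lambda,M)[u]$. The corresponding class $\xi$ therefore restricts there to an element of $\pi^*H_R^*(\Lambda,M)[u]$, and $\iota_!$ annihilates this group. Thus $\pi^*\tilde x_j$ and $\tilde x_j'$ lie in $\ker\rho_\infty$. Multiplying the lifts by powers of $w$ completes the proof.
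\end{proof}

Since $4(n-1)$ divides $N$, the odd generators have degree $n-1$ and the even generators have degree $3(n-1)$ modulo $4(n-1)$. Multiplication by $1,w,\dots,w^{n-1}$ raises degrees by at most $n-1$. This has two consequences.
\begin{itemize}
\item[(D1)] A homogeneous element of $E$, in a degree in which $O$ is nonzero, lies in $eE$. It is therefore annihilated by $e$.
\item[(D2)] The space $wO$ is zero in the degrees of the odd generators.
\end{itemize}

\subsection{Doubling}
For a finite-dimensional module $V$ over $\F[w]/(w^n)$ we set
\[
d(V)=\dim V-n\rk(w^{n-1}:V\to V).
\]
This is the total dimension of the Jordan blocks of $w$ of size less than $n$. So $d$ is additive under direct sums and nonnegative, and it vanishes exactly on free modules.

We write $d(a)=d(V_a)$. \emph{The function $d(a)$ is bounded.} Indeed, by Lemma \ref{lem:trunc} (1) the generators of degree at most $\alpha a-C_1-2n$ span a free $\mathcal S$-module that injects into $V_a$, and only a bounded number of the other generators have nonzero image.

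Let $O_b$ and $E_b$ be the images of $O$ and $E$ in $B_b$. The inequality and the statement about $e$ in the next proposition are adapted from \cite{OAI}. The statement about $d$ is the additional ingredient.

\begin{prp}\label{prp:doubling}
Let $b$ be regular and $a=b/2$. Then $T(b)\geq T(a)$. If equality holds, then multiplication by $e$ is injective on $O_b$, and
\[
d(b)\geq d(a)+2d(O_b).
\]
\end{prp}
\begin{proof}
The Gysin sequence of the index two subgroup $R<K$ gives
\[
0\to A_b/uA_b\to B_b\to\ker(u:A_b\to A_b)\to0 .
\]
So $A_b$ is a finitely generated graded $\F[u]$-module. It is the sum of a free module and of, say, $t$ nonzero modules of the form $\F[u]/(u^i)$.

The group $A_b$ is the relative $\tau$-equivariant cohomology of $(\Lambda^b\times S^N)/R$, and the fixed point set of $\tau$ in this space is $(\Lambda^a\times S^N)/R$. By the localization theorem \cite[Ch.~III]{tD}, applied to the compact model from Section \ref{sub:loop}, the map $\rho_b$ becomes an isomorphism when $u$ is inverted. Hence $\ker\rho_b$ is the torsion submodule of $A_b$, and $A_b$ has rank $\dim B_a$. It follows that
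\begin{equation}\label{eq:smith}
\dim B_b=\dim B_a+2t .
\end{equation}
The image $\Theta$ of $\ker\rho_b$ in $B_b$ has dimension $t$. It contains $O_b$ by Proposition \ref{prp:global}.

Let $\tilde A\subset A$ be the preimage of $O\oplus E$, and let $L$ be the image of $\tilde A$ under $A\to A_b\to B_a[u]$. This map factors through $B[u]$, so $L$ is an $\F[u,w]$-submodule of $V_a[u]$. In particular, $L$ is free over $\F[u]$ of rank at most $\dim V_a$. Viewing $L$ as a submodule of $A_b/\ker\rho_b$, we obtain a $w$-linear map
\begin{equation}\label{eq:special}
L/uL\to(E_b+\Theta)/\Theta .
\end{equation}
It is surjective because all classes in $E$ lift. From $V_b=E_b+O_b+eO_b$ we now get
\begin{equation}\label{eq:chain}
\begin{split}
\dim V_b&\leq\dim(E_b+\Theta)+\dim eO_b\\
&\leq\rk L+t+\dim O_b\;\leq\;\dim V_a+2t .
\end{split}
\end{equation}
Together with \eqref{eq:smith} this gives $T(b)\geq T(a)$.

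Suppose that $T(b)=T(a)$, so that equality holds throughout \eqref{eq:chain}. The last equality gives $O_b=\Theta$ and $\rk L=\dim V_a$. The second shows that $e$ is injective on $O_b$ and that \eqref{eq:special} is an isomorphism. The first gives $V_b=(E_b+O_b)\oplus eO_b$. By (D1) the class $e$ annihilates $E_b\cap O_b$, so this intersection is zero. Thus
\[
V_b\cong E_b\oplus O_b\oplus O_b\quad\text{and}\quad E_b\cong L/uL
\]
as $\F[w]$-modules. Because $L$ has full rank in $V_a[u]$, the rank of $w^{n-1}$ on $L$ equals its rank on $V_a$. The rank of a matrix over $\F[u]$ does not increase on setting $u=0$. Since $\dim L/uL=\dim V_a$, we obtain $d(E_b)\geq d(V_a)$, and the claim follows.
\end{proof}

\subsection{Periodicity of the geodesic flow}
We denote the image of $z\in B$ in $B_a$ by $z|_a$. The following Lusternik--Schnirelmann argument is of the kind used in \cite{MS,GGM}.

\begin{lem}\label{lem:LS}
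Let $z\in B$ and $c>0$. Suppose that $z|_a=0$ for all $a<c$ and that $ew^{n-1}z|_b\neq0$ for all $b>c$. Then all geodesics are closed.
\end{lem}
\begin{proof}
Let $Z\subset\Lambda$ be the compact, possibly empty, set of closed geodesics of length $c$. Suppose that some $v\in SM$ is not the initial direction of a geodesic in $Z$. The same is then true of $-v$. For small $\varepsilon>0$ we assign to a loop $\gamma$ near $Z$ the direction of
\[
\exp_{\gamma(0)}^{-1}\gamma(\varepsilon)-\exp_{\gamma(0)}^{-1}\gamma(-\varepsilon).
\]
This defines an $R$-equivariant map $U\to SM\setminus\{\pm v\}$ on an invariant open neighborhood $U$ of $Z$, and the map covers the evaluation at $0$. So on $U$ the class $ew^{n-1}$ of degree $2n-1$ is pulled back from the complement of a point in $PTM$. This is a connected noncompact manifold of dimension $2n-1$. Hence $ew^{n-1}$ vanishes on $U$.

For small $\delta>0$ the gradient flow deforms $\Lambda^{c+\delta}$ into $\Lambda^{c-\delta}\cup U$, equivariantly and relative to $M$. The class $z$ comes from the pair $(\Lambda,\Lambda^{c-\delta})$, and $ew^{n-1}$ comes from $(\Lambda,U)$. Their product thus comes from $(\Lambda,\Lambda^{c-\delta}\cup U)$. It follows that $ew^{n-1}z|_{c+\delta}=0$, a contradiction.
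\end{proof}

\begin{prp}\label{prp:bounded}
If $T$ is bounded, then the metric is Zoll.
\end{prp}
\begin{proof}
Order the pairs $(T(a),d(a))$ lexicographically. They take finitely many values, so the maximum is attained on some open interval $I$ of regular values. By Proposition \ref{prp:doubling} the pair at a regular $b$ is at least the pair at $b/2$. Hence for $k\geq1$ and every regular $b\in2^kI$ the maximum is attained both at $b$ and at $b/2$. By the same proposition, for such $b$ the class $e$ is injective on $O_b$, and $O_b$ is free over $\F[w]/(w^n)$.

Let $c_j=\inf\{a: x_j|_a\neq0\}$. Lemma \ref{lem:trunc} (1) gives $|\alpha c_j-i_j|\leq C_1$. So for large $k$ there is an odd $j$ with $c_j\in2^kI$. Let $b\in2^kI$ be regular with $b>c_j$. Then $x_j|_b$ is a nonzero element of $O_b$, and by (D2) it does not lie in $wO_b$. Since $O_b$ is free, $wO_b$ is the kernel of $w^{n-1}$ on $O_b$. Thus $w^{n-1}x_j|_b\neq0$, and hence $ew^{n-1}x_j|_b\neq0$.

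As $b$ can be taken arbitrarily close to $c_j$, the last conclusion holds for all $b>c_j$. By Lemma \ref{lem:LS} all geodesics are closed, and by Section \ref{sub:zoll} the metric is Zoll.
\end{proof}

\begin{proof}[Proof of Theorem A]
Zoll metrics satisfy $W\equiv0$ by Section \ref{sub:zoll}. Suppose that the metric is not Zoll and let $C$ be given. By Proposition \ref{prp:bounded} there is an open interval $I$ of regular values on which $T>C_1(1+C)$. By Proposition \ref{prp:doubling} this inequality holds at all regular values in $\bigcup_k2^kI$. There we have $W>C$ by Lemma \ref{lem:trunc} (2).
\end{proof}

\section{Virtual periods}\label{sec:periods}

\subsection{Iteration of critical levels}
If $c$ is isolated among the lengths of closed geodesics, then
\[
\beta(c)=\dim H^*(\Lambda^{c+\delta},\Lambda^{c-\delta})
\]
is finite and independent of small $\delta>0$. For isolated closed geodesics the next lemma goes back to Gromoll and Meyer \cite{GM}.

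\begin{lem}\label{lem:iteration}
Suppose that the lengths $c$ and $mc$ are isolated, where $m\in\mathbb N$. Suppose further that every closed geodesic of length $mc$ is the $m$-th iterate of a closed geodesic with the same nullity. Then $\beta(mc)=\beta(c)$.
\end{lem}
\begin{proof}
Let $X$ be a finite-dimensional model of $\Lambda^{mc+1}$ by broken geodesics whose number of vertices is a large multiple of $m$. Let $f$ be the energy minus $(mc)^2$. The group $\Z_m$ acts on $X$ and preserves $f$. Its fixed submanifold $X_0$ is a model of $\Lambda^{c+1/m}$, and we put $f_0=f|_{X_0}$. By assumption $f$ and $f_0$ have the same compact critical set $Z$ at level $0$.

We first claim that, for small $\delta>0$,
\begin{equation}\label{eq:local}
H^*(\{f<\delta\},\{f<-\delta\})\cong\varinjlim_{U\supset Z}H^*(U,U\cap\{f<0\}),
\end{equation}
where $U$ runs over open neighborhoods. As $0$ is an isolated critical value, the left hand side does not depend on $\delta$, and $\{f<-\delta\}$ may be replaced by $\{f<0\}$. By excision it equals the analogous limit over neighborhoods of the compact set $f^{-1}(0)$. That limit is the hypercohomology over $f^{-1}(0)$ of the complex of sheaves $R\Gamma_{\{f\geq0\}}\F$ \cite[Ch.~II]{KS}. The stalks of this complex are acyclic at the regular points of $f^{-1}(0)$. We may therefore take the hypercohomology over $Z$ instead, which is the right hand side of \eqref{eq:local}. The same formula holds for $f_0$.

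Let $\nu$ be the normal bundle of $X_0$ with respect to an invariant metric. By symmetry $df$ vanishes on $\nu$, and along $Z$ the Hessian of $f$ respects the splitting $TX_0\oplus\nu$. The assumption on the nullities says that it is nondegenerate on $\nu$. The Morse lemma with parameters yields a splitting $\nu=\nu_+\oplus\nu_-$ and tubular coordinates near $Z$ in which
\[
f(x,y_+,y_-)=f_0(x)+|y_+|^2-|y_-|^2 .
\]
The sets $U=\{x\in U_0,\ |y_\pm|<\varepsilon\}$, where $U_0$ is a neighborhood of $Z$ in $X_0$ with $|f_0|<\varepsilon^2/4$, form a neighborhood basis of $Z$.

After contracting $y_+$, the pair $(U,U\cap\{f<0\})$ becomes the open disc bundle of $\nu_-$ over $U_0$, relative to $Q=\{|y_-|^2>f_0\}$. We have $\{f_0<0\}\subset Q\subset\{f_0<0\}\cup\{y_-\neq0\}$. Both $Q\cap\{y_-\neq0\}$ and $\{y_-\neq0\}$ deformation retract onto $\{|y_-|=3\varepsilon/4\}$. By Mayer--Vietoris the second inclusion is thus an isomorphism in cohomology. The Thom isomorphism now gives
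\[
H^*(U,U\cap\{f<0\})\cong H^{*-\rk\nu_-}(U_0,U_0\cap\{f_0<0\}),
\]
compatibly with shrinking $U$. Here we treat separately the finitely many open and closed pieces on which $\rk\nu_-$ is constant. Passing to the limit proves the lemma.
\end{proof}

\subsection{Proof of Theorem B}
Suppose that $\sum_{p\in\Per}1/p<\infty$. Then $\#(\Per\cap(0,s])$ is finite for all $s$, and it is $o(s)$ as $s\to\infty$. In particular, all lengths of closed geodesics are isolated.

For such a length $c$ let $\Per_c=\{p\in\Per:c/p\in\mathbb N\}$, and let $c_0$ be the least common multiple of this nonempty finite set. Then $c=mc_0$ with $m\in\mathbb N$. A closed geodesic of length $c$ is an iterate of a prime one, of length $\ell\in\Per_c$ and with linearized Poincar\'e map $P$. If $\lambda$ is an eigenvalue of $P$ with $\lambda^{c/\ell}=1$ and $q$ is its order, then $q\ell\in\Per_c$, and so $\lambda^{c_0/\ell}=1$. Hence
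\[
\ker(P^{c/\ell}-1)=\ker(P^{c_0/\ell}-1),
\]
that is, the two iterates have the same nullity. Lemma \ref{lem:iteration} gives $\beta(c)=\beta(c_0)$. So $\beta(c)$ depends only on $\Per_c$.

Choose a finite set $\Per'\subset\Per$ with $D\sum_{p\in\Per\setminus\Per'}1/p<1/2$. Call a regular value $b$ \emph{good} if $[b,b+D]$ contains no multiple of an element of $\Per\setminus\Per'$. By Theorem \ref{thm:input} (2) we have
\[
W(b)\leq\sum_{b<c\leq b+D}\beta(c).
\]
For good $b$ the number of summands is bounded, and each $\Per_c$ that occurs is a subset of $\Per'$. Thus there is a constant $C$ with $W(b)\leq C$ for all good $b$.

Now let $I$ be any bounded nonempty open interval in $(0,\infty)$ and put $J=2^kI$. The set of points in $J$ that are not good has measure at most
\[
\sum_{\substack{p\in\Per\setminus\Per'\\ p\leq\sup J+D}}D\Big(\frac{|J|+D}{p}+1\Big)\leq\frac{|J|+D}{2}+o(2^k).
\]
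For large $k$ this is less than $|J|$, so $J$ contains a good value. Hence alternative (2) of Theorem A fails, and the metric is Zoll.\qed

\subsection{Proof of Corollary C}
(1) A Morse--Bott energy has only finitely many critical values below any bound. By Theorem B it therefore suffices to show that every virtual period $q\ell$ of a prime closed geodesic $\gamma$ is itself the length of a prime closed geodesic. The circle acts on the critical manifold through $\gamma^q$, and the isotropy group of $\gamma^q$ is $\Z_q$. The tangent space at $\gamma^q$ is the space of periodic Jacobi fields. The group $\Z_q$ acts faithfully on it, because the Poincar\'e map of $\gamma$ has an eigenvalue of order $q$ or $q=1$. By the slice theorem there are points near $\gamma^q$ with trivial isotropy group. These are prime closed geodesics of length $q\ell$.

(2) Suppose that the sum over the congruence classes is finite. A class of length $\ell$ contributes at most $2n-1$ virtual periods, each at least $\ell$. So $g$ is Zoll by Theorem B, and there are only finitely many classes.

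Let $G$ be the identity component of the isometry group, and let $S^1$ act on $SM$ by the geodesic flow. The compact group $G\times S^1$ has finitely many orbits on the connected manifold $SM$, and so it acts transitively. Thus $SM/G$ is a homogeneous space of $S^1$. If it were a circle, an orbit of the geodesic flow would map onto it with nonzero degree. This is impossible since $SM$ is simply connected. Hence $G$ acts transitively on $SM$, that is, $g$ is two-point homogeneous. It is then symmetric of rank one \cite{Sz}, and on a sphere this means constant curvature.\qed

\end{document}
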